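\documentclass[11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}
\title{On tight $2$-designs in Hamming association schemes\\ over non-prime-power alphabets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $q$ be twice an odd prime power. We prove that some Hamming scheme $H(n,q)$ contains a tight $2$-design, i.e., an orthogonal array of strength $2$ attaining Rao's bound, if and only if $q\equiv2\pmod 8$. For such $q$ we construct one with $q^k$ points for every sufficiently large $k$. Hence affine resolvable designs with the parameters of an affine geometry of order $q$ exist for $q=10,18,26,34,\ldots$, although these are not prime powers.
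\end{abstract}

\section{Introduction}
An $N\times n$ array over an alphabet of size $q$ is an {\it orthogonal array of strength $t$} if any $t$ of its columns show each of the $q^t$ words the same number of times. Its rows form a $t$-design in the Hamming scheme $H(n,q)$ in the sense of Delsarte~\cite{D}. For $t=2e$, Rao~\cite{R} proved that
\[
N\ge\sum_{i=0}^e\binom ni(q-1)^i,
\]
and the design is {\it tight} if equality holds.

For $q\ge3$ and $e\ge2$, the only tight $2e$-design is the dual of the ternary Golay code. This is due to Hong~\cite{H} for $e\ge3$, and to Noda~\cite{N} and Gavrilyuk, Suda and Vidali~\cite{GSV} for $e=2$. What remains is the case $e=1$, where $N=1+n(q-1)$.

A tight $2$-design in $H(n,q)$ is the same thing as an affine resolvable $2$-design with $n$ parallel classes of $q$ blocks each~\cite{B,PB}. Hadamard matrices give examples with $q=2$, the affine geometries $AG(k,q)$ give examples for prime powers $q$, and the case $n=q+1$ is that of affine planes of order $q$. As far as we know, $q$ is a prime power in every published example, and it has long been conjectured that this is always so; see \cite{S76,BJL} and the recent account in~\cite{GS}. In the other direction there is an analogue of the Bruck--Ryser theorem, due to Shrikhande~\cite{S51}.

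\begin{theorem}\label{thm:shr}
If $q\equiv2\pmod4$ and $H(n,q)$ contains a tight $2$-design for some $n\ge2$, then $q$ is a sum of two squares.
\end{theorem}

We show that the conjecture is false, and that the converse of Theorem~\ref{thm:shr} holds when $q/2$ is a prime power.

\begin{theorem}\label{thm:main}
Let $q=2s$, where $s\equiv1\pmod4$ is a prime power. For every sufficiently large $k$, there is a tight $2$-design with $q^k$ points in $H(n,q)$, where $n=(q^k-1)/(q-1)$. Equivalently, there is an affine resolvable $2$-$\bigl(q^k,q^{k-1},\frac{q^{k-1}-1}{q-1}\bigr)$ design.
\end{theorem}

For instance, designs with the parameters of an affine geometry of order $10$ exist in all large dimensions, whereas there is no affine plane of order $10$~\cite{LTS}.

Here is the plan of the proof. A tight $2$-design on a set $X$ is an orthogonal decomposition of the mean-zero functions on $X$ into subspaces, one for each column. Generalized Hadamard matrices over a group of order $q$ enlarge such decompositions~\cite{BB}, so we first construct these matrices; none is listed in \cite{dL,BCLS} for a group whose order is not a prime power. The usual recursion has no starting point, however, and it leaves a subspace uncovered. We therefore describe a class of subspaces which can be absorbed into columns after $X$ is enlarged. Next we find a formal identity between decompositions of a small space, using $s\equiv1\pmod4$. Finally we realize this identity in a large Cartesian product, and all that is left over there can be absorbed.

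Several ideas are borrowed. We use Gauss sums to simulate signs as in \cite{J,Daw,dLD}, we combine anticommuting matrices with circulants of symmetric support as Craigen does~\cite{C}, and Lemma~\ref{lem:comp} is a variant of Golay's recursion~\cite{G}. The passage from a signed solution to a true one is modelled on the absorption method~\cite{GKLO} and on the tiling theorem of Gruslys, Leader and Tan~\cite{GLT}.

Together with the results quoted above, Theorem~\ref{thm:main} settles existence for these alphabets in every even strength.

\begin{corollary}\label{cor:all}
Let $q$ be twice an odd prime power and $e\ge1$. There is a tight $2e$-design in $H(n,q)$ for some $n\ge2e$ if and only if $e=1$ and $q\equiv2\pmod8$.
\end{corollary}

Section~\ref{sec:pre} fixes notation and collects the known results that we need. Generalized Hadamard matrices are constructed in Section~\ref{sec:gh}, and absorbable subspaces are treated in Section~\ref{sec:abs}. Section~\ref{sec:main} contains the formal identity and the proof of Theorem~\ref{thm:main}.

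\section{Preliminaries}\label{sec:pre}
Except in Section~\ref{sec:oa}, $s\equiv1\pmod 4$ is a prime power and $q=2s$. We put $F=\F_s$ and $G=G_2\times G_s$, where $G_2=\Z_2$ and $G_s=(F,+)$. When convenient we identify $G_2$ with $\{\pm1\}$.

\subsection{Orthogonal arrays and decomposable subspaces}\label{sec:oa}
For a finite set $X$, let $V(X)$ be the space of real functions on $X$, with the average of $fg$ as inner product, and let $V_0(X)$ consist of the functions of mean zero. Functions on a factor of a product are regarded as functions on the product. The symbols $\oplus$ and $\ominus$ denote orthogonal sums and complements.

A map $f$ from $X$ onto an $r$-set is {\it balanced} if its fibres have equal size. We write $V(f)$ for the space of functions constant on these fibres, use $V(\cP)$ likewise for a partition $\cP$, and put $A(f)=V(f)\cap V_0(X)$. If $r=q$, we call $A(f)$ a {\it column}. A subspace is {\it decomposable} if it is an orthogonal sum of columns.

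Two balanced maps $f,f'$ take each pair of values equally often if and only if $A(f)\perp A(f')$. By counting dimensions, {\it a tight $2$-design with $|X|$ points exists if and only if $V_0(X)$ is decomposable.}

\begin{proof}[Proof of Theorem~\ref{thm:shr}]
Since $q^2\mid N=1+n(q-1)$, we have $N\equiv0$ and $n-1\equiv nq\equiv2\pmod4$. The decomposition of $V_0(X)$ gives an equivalence $N\langle1\rangle\oplus(n-1)\langle N\rangle\cong nq\langle N/q\rangle$ of rational quadratic forms. As $4\langle a\rangle\cong4\langle1\rangle$ for $a>0$, Witt cancellation yields $2\langle N\rangle\cong2\langle N/q\rangle$. Hence $q$ is a sum of two squares.
\end{proof}

\subsection{Generalized Hadamard matrices}
Consider square matrices $U$ whose entries are blank or lie in a finite abelian group. A character $\chi$ is applied to $U$ entrywise, a blank going to $0$. We call $U$ a {\it weighing matrix} if $\chi(U)\chi(U)^*$ is scalar for every $\chi\ne1$, and a {\it generalized Hadamard matrix} (GH matrix) if in addition it has no blanks. Kronecker products and homomorphic images of GH matrices are GH matrices. An integer is {\it admissible} if it is the order of a GH matrix over $G$.

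Let $K$ be a GH matrix with columns indexed by $Y$ and rows $K_0,K_1,\ldots$, normalized so that $K_0=0$. Let $g$ be a balanced map from another set to the same group. For each $\chi\neq1$ the vectors $\chi(K_t)$ form an orthogonal basis, so
\begin{equation}\label{eq:gh}
V(Y)\otimes A(g)=\bigoplus_tA(g+K_t),\qquad V_0(Y)\otimes A(g)=\bigoplus_{t\ne0}A(g+K_t).
\end{equation}
Since $V_0(G^e)=\bigoplus_{i<e}V(G^i)\otimes V_0(G)$, we obtain the following lemma.

\begin{lemma}\label{lem:tower}
\begin{enumerate}
\item If $T$ is decomposable and $|Y|$ is admissible, then $T\otimes V(Y)$ and $T\otimes V_0(Y)$ are decomposable.
\item If $|Y|q^i$ is admissible for all $i\ge0$, then $V(Y)\otimes V_0(G^e)$ is decomposable.
\end{enumerate}
\end{lemma}

A family of $\pm1$-valued functions on an abelian group is {\it complementary} if $\sum_f\sum_zf(z)f(z+d)=0$ for all $d\ne0$. Equivalently, $\sum_f|\hat f|^2$ is constant, where $\hat f(\xi)=\sum_zf(z)\overline{\xi(z)}$. A family of $G$-valued maps $X$ is {\it complementary} if $\sum_X|\widehat{\chi(X)}|^2$ is constant for every $\chi\ne1$. Two complementary families on two groups give, by taking all products, one on the direct product.

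We use the following known results. The quadratic character of a finite field is denoted by $\eta$.

\begin{theorem}\label{thm:known}
\begin{enumerate}
\item {\rm\cite{J,Daw,dL}} There are GH matrices over $G_s$ of orders $s$, $2s$ and $4s$.
\item {\rm\cite{Ch}} For each $j\ge1$, the group $\Z_2^2\times F^{4j}$ has a Hadamard difference set, i.e., a $\pm1$-valued function with $|\hat f|$ constant. In particular, there is a Hadamard matrix of order $4s^4$, and the restrictions of $f$ to the four cosets of $F^{4j}$ form a complementary quadruple on $F^{4j}$.
\item {\rm(From Weil's bound \cite[Theorem 5.41]{LN}.)} Given a $\pm1$-matrix $(\epsilon_{ij})$, every sufficiently large finite field of odd order contains elements $a_i,b_j$ with $\eta(a_i-b_j)=\epsilon_{ij}$.
\item {\rm\cite{P}} In a finite field of odd order, $\sum_z\eta(z)\eta(z+d)=-1$ for $d\ne0$. Consequently there is a conference matrix of order $s+1$, i.e., a matrix with zero diagonal, other entries $\pm1$, and orthogonal rows.
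\end{enumerate}
\end{theorem}

\subsection{Two elementary lemmas}
Put $M^{(0)}=M$ and $M^{(1)}=M^*$. For square matrices $M_1,\ldots,M_u$ of the same order, let $K(M_1,\ldots,M_u)$ be the Hermitian block matrix indexed by $\F_2^u$ which has the block $(-1)^{x_1+\cdots+x_{a-1}}M_a^{(x_a)}$ in position $(x,x+e_a)$ and no other blocks.

\begin{lemma}\label{lem:koszul}
If the $M_a$ are commuting normal matrices, then $K(M_1,\ldots,M_u)^2=I\otimes\sum_aM_aM_a^*$.
\end{lemma}
\begin{proof}
The $M_a$ also commute with each other's adjoints. For $a\ne b$, the two paths from $x$ to $x+e_a+e_b$ contribute $M_a^{(x_a)}M_b^{(x_b)}$ with opposite signs.
\end{proof}

A multiset of subsets of $X$ is {\it regular} if every point of $X$ lies in the same number of its members. The next lemma is in the spirit of~\cite{GJ}.

\begin{lemma}\label{lem:lattice}
Let $|X|=dn$ with $d\ge3$. Every regular multiset of $n$-subsets of $X$ is an integer linear combination of partitions of $X$ into $n$-subsets.
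\end{lemma}
\begin{proof}
Work in the free abelian group on the $n$-subsets, modulo all partitions. For an $(n-1)$-set $B$ avoiding $x$ and $y$, put $\delta_B=[B\cup x]-[B\cup y]$. Comparing two partitions shows that $\delta_B=\delta_{B'}$ for disjoint $B,B'$. Any two such sets are disjoint from a third, so $\delta_B=\delta(x,y)$ is independent of $B$. Also $\delta(x,y)+\delta(y,z)=\delta(x,z)$, so $\delta(x,y)=\phi(x)-\phi(y)$ for some $\phi$. Therefore $[C]=\phi_0+\sum_{x\in C}\phi(x)$ with $\phi_0$ independent of $C$. A multiset covering each point $\rho$ times thus has the same class as $\rho$ partitions, namely $0$.
\end{proof}

\section{Generalized Hadamard matrices over $\Z_2\times\F_s$}\label{sec:gh}
The aim of this section is the following tool.

\begin{theorem}\label{thm:gh}
For every $c\ge0$, the integer $2^is^j$ is admissible whenever $|i-j|\le c$ and $i$ is sufficiently large.
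\end{theorem}

We prepare two kinds of complementary families and an array into which they will be substituted.

\begin{lemma}\label{lem:comp}
There is an integer $v_0$, a product of powers of $2$ and $s$, with the following property. For every $c$, if $|i-j|\le c$ and $i$ is sufficiently large, then some abelian group of order $2^is^j$ carries a complementary family of $v_0$ maps to $G$.
\end{lemma}
\begin{proof}
Let $M\in\{64s^4,4s^4\}$. By Theorem~\ref{thm:known}, there are a Hadamard matrix $A$ and a GH matrix $B$ over $G_s$, both indexed by $\Z_M$. For $x_{-1},x_0\in\Z_M$ define a map $\Z_M^n\to G$ by
\[
(x_1,\ldots,x_n)\longmapsto\Bigl(\prod_{l=1}^nA(x_{l-1},x_l),\ \sum_{l=1}^nB(x_{l-2},x_l)\Bigr).
\]
These $M^2$ maps are complementary. Indeed, let $l$ be the first nonzero position of a shift $d$. In the total autocorrelation at $d$, the sum over $x_{l-2}$ vanishes if $\chi$ is nontrivial on $G_s$, and the sum over $x_{l-1}$ vanishes otherwise.

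On a group of order $g\le q^3$, the family of all maps to $G$, each taken $q^{q^3-g}$ times, is complementary. Taking products, we obtain families of one fixed size on groups of order
\[
2^as^b(64s^4)^l(4s^4)^{t-l}=2^{2t+4l+a}s^{4t+b}\qquad(0\le a,b\le3,\ 0\le l\le t).
\]
These include the required orders.
\end{proof}

\begin{lemma}\label{lem:quad}
Let $E$ be a field of order $Q=s^{4j}$. For every sufficiently large $n$, there are $n$ quadruples of $\pm1$-valued functions on $E^3$ such that the $4n$ functions are complementary, and the functions of each quadruple are invariant under translation by a common one-dimensional subspace.
\end{lemma}
\begin{proof}
For a quadruple, let $R(d)$ be the average of $f(z)f(z+d)$ over $z$ and over its four members $f$. For a subspace $\Pi$ of dimension $1$ or $2$, Theorem~\ref{thm:known}(2) applied to $E^3/\Pi$ gives a quadruple $\mathcal Q_\Pi$ whose $R$ is the indicator function of $\Pi$. For a line $\theta$, identify the group $E^3/\theta$ with $\F_{Q^2}$, and take twice each of the two functions that equal $\eta$ away from $0$ and $\pm1$ at $0$. By Theorem~\ref{thm:known}(4), this quadruple $\mathcal Q'_\theta$ has $R=1$ on $\theta$ and $R=-Q^{-2}$ elsewhere.

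Take every $\mathcal Q'_\theta$ with multiplicity $Q(Q+1)$, and $\mathcal Q_\Pi$ once for every plane $\Pi$. For $d\ne0$, the values $R(d)$ add up to
\[
Q(Q+1)\bigl(1-(Q^2+Q)Q^{-2}\bigr)+(Q+1)=0.
\]
This solves the problem for $n_0=(Q^2+Q+1)^2$. Replacing one $\mathcal Q_\Pi$ by the $Q+1$ quadruples $\mathcal Q_\theta$ with $\theta\subset\Pi$ solves it for $n_0+Q$. These two numbers are coprime, and a union of solutions is a solution.
\end{proof}

\begin{lemma}\label{lem:array}
For every $v$ there are an integer $h$, with $h/v$ a power of $2$, an array $(x_{ij})$ of symbols from $\{x_1,\bar x_1,\ldots,x_v,\bar x_v\}$, and $\pm1$-matrices $\epsilon,\epsilon'$, all indexed by $I=\Z_h\times\Z_2$, such that the following holds. If $\sigma$ is $\epsilon$, $\epsilon'$ or their entrywise product, then
\[
\Omega_\sigma(x,\zeta)=\bigl(\sigma_{ij}\,x_{ij}\,\zeta^{(-1)^{i_2+j_2}}\bigr)_{i,j\in I}
\]
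satisfies $\Omega_\sigma\Omega_\sigma^*=(2h/v)\sum_a|x_a|^2\cdot\mathrm{Id}$ for all complex $x_1,\ldots,x_v$ and $|\zeta|=1$. Here $i_2,j_2$ are the $\Z_2$-coordinates of $i,j$.
\end{lemma}
\begin{proof}
We first find one suitable sign matrix. Let $S$ and $R$ be the permutation matrices of the two generators of $\Z_{4v}\times\Z_2$. Apply Lemma~\ref{lem:koszul} to the $2v$ matrices
\[
x_a(S^{2a-1}+S^{1-2a}),\qquad x_a(S^{2a-1}-S^{1-2a})R\qquad(1\le a\le v).
\]
The square of the resulting matrix is $4\sum|x_a|^2\cdot\mathrm{Id}$. Keep the rows whose $\Z_{4v}$-coordinate is even and the columns whose $\Z_{4v}$-coordinate is odd. The supports of the $2v$ matrices are symmetric, and they partition the pairs of opposite parity. Hence each remaining row has exactly one nonzero entry in each remaining set of columns $\F_2^{2v}\times\{g\}$. Multiplying each of these sets by a Hadamard matrix of order $4^v$ gives an array with entries $\pm x_a,\pm\bar x_a$. Now take the Kronecker product with the $4\times4$ matrix
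\[
\bigl((-1)^{i_1j_2+i_2j_1}\zeta^{(-1)^{i_2+j_2}}\bigr)\qquad(i_1,i_2,j_1,j_2\in\Z_2),
\]
whose rows are orthogonal. We get an array of the required form for one sign matrix $\sigma^0$, say of order $n$.

Let $\varphi(z)=(-1)^{\Tr z}$ on $\F_4$. Choose $\alpha_i,\beta_j\in\F_4^n$ with $\varphi(\alpha_i\cdot\beta_j)=\sigma^0_{ij}$, for example with the $\alpha_i$ the standard basis. Replace position $(i,j)$ by a block of positions $(y,z)\in\F_4^n\times\F_4^n$, all with the same symbol and the same power of $\zeta$, and put
\[
\Delta=\sum_l(y_lz_l+\alpha_{il}^2z_l^2+\beta_{jl}^2y_l^2).
\]
Since $\Tr(z^2)=\Tr z$, for $\tau\in\F_4^*$ we have
\[
\varphi(\tau^2\Delta)=\sigma^0_{ij}\,\varphi\bigl((\tau y+\alpha_i)\cdot(\tau z+\beta_j)\bigr).
\]
Thus, up to permuting rows and columns, each of these three sign matrices yields the Kronecker product of the previous array with a Hadamard matrix. The third is the entrywise product of the other two.
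\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gh}]
{\it Step 1: the ingredients.}
Apply Lemma~\ref{lem:array} with $v=16v_0$. Choose an extension $E$ of $F$ of order $Q=s^{4j}$ containing elements with $\eta(a_i-b_j)=\epsilon_{ij}$. Put $\Gamma_1=E^3$ and $\Gamma_2=F^{4j'}$. We take $j'$ so large that Lemma~\ref{lem:quad} provides quadruples $\mathcal Q_t$ indexed by the $F$-linear forms $t$ on $\Gamma_2$. Let $\mathcal Q_t$ be invariant under $E\theta_t$, and fix an $E$-linear form $\ell_t$ on $\Gamma_1$ with $\ell_t(\theta_t)=1$.

Let $\Gamma_3$ be any group from Lemma~\ref{lem:comp}, and put $\Gamma=\Gamma_1\times\Gamma_2\times\Gamma_3$. Let $X_{t,1},\ldots,X_{t,v}\colon\Gamma\to G$ be the products of three factors: a member of $\mathcal Q_t$, a member of a fixed complementary quadruple on $\Gamma_2$, and a member of the complementary family on $\Gamma_3$. For a map $X$ to $G$, let $X^*(z)$ be the inverse of $X(-z)$. The Fourier transform of $\chi(X^*)$ is the complex conjugate of that of $\chi(X)$.

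Consider the pairs $\kappa=(t,\mu)$, where $\mu$ is an $E$-linear form on $\Gamma_1$ with $\mu(\theta_t)=0$. There are $u=Q^2|\Gamma_2|$ of them, and we identify them with $1,\ldots,u$. For such a pair and $i,j\in I$, define $\Phi_{ij}\colon\Gamma\to G$ as the product in $G$
\[
\Phi_{ij}(z)=X(z)\cdot\Bigl(\epsilon'_{ij},\ \Tr_{E/F}\Bigl(\frac{\ell_t(z_1)^2}{a_i-b_j}+\mu(z_1)\Bigr)+t(z_2)\Bigr),
\]
where $X=X_{t,a}$ if $x_{ij}=x_a$, and $X=X_{t,a}^*$ if $x_{ij}=\bar x_a$. Let $M_\kappa$ be the matrix indexed by $I\times\Z_{4u}\times\Gamma$ whose entry in position $((i,p,z),(j,p',z'))$ is $\Phi_{ij}(z-z')$ if $p-p'=(-1)^{i_2+j_2}(2\kappa-1)$, and is blank otherwise.

\smallskip\noindent{\it Step 2: Fourier analysis.}
Fix a nontrivial additive character $\psi$ of $F$ and put $\psi_E=\psi\circ\Tr_{E/F}$. Let $\chi(\pm1,b)=(\pm1)^\delta\psi(cb)$ be a nontrivial character of $G$, with $\delta\in\{0,1\}$ and $c\in F$. The matrix $\chi(M_\kappa)$ commutes with the translations of $\Z_{4u}\times\Gamma$. It therefore splits into $I\times I$ matrices $\widehat M_\kappa$, one for each character of this group. Fix such a character and let $\xi$ be its restriction to $\Gamma$. We claim that
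\begin{equation}\label{eq:flat}
\widehat M_\kappa\widehat M_\kappa^*=\lambda_\kappa\,\mathrm{Id},\qquad\text{with $\textstyle\sum_\kappa\lambda_\kappa$ depending only on $\chi$},
\end{equation}
and that only one $\lambda_\kappa$ is nonzero if $\delta=0$.

If $c=0$, then $\widehat M_\kappa=\Omega_{\epsilon'}(y,\zeta)$, where $y_a=\widehat{\chi(X_{t,a})}(\xi)$ and $\zeta$ is a root of unity. The claim follows from Lemma~\ref{lem:array}, since the union of the $\mathcal Q_t$ and the families on $\Gamma_2$ and $\Gamma_3$ are complementary.

Let $c\ne0$, and write $\xi(\tau\theta_t)=\psi_E(\nu\tau)$ for $\tau\in E$. We have $\Gamma=E\theta_t\times\Gamma'$ with $\Gamma'=\ker\ell_t\times\Gamma_2\times\Gamma_3$. The Fourier transform of $\chi(\Phi_{ij})$ factors accordingly, because $X$ and $\mu$ are invariant under $E\theta_t$. The first factor is
\[
\sum_{\tau\in E}\psi_E\Bigl(\frac{c\tau^2}{a_i-b_j}-\nu\tau\Bigr)=g\,\eta(c)\,\epsilon_{ij}\,\psi_E\Bigl(\frac{-\nu^2a_i}{4c}\Bigr)\psi_E\Bigl(\frac{\nu^2b_j}{4c}\Bigr),
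\]
where $g$ is the quadratic Gauss sum and $|g|^2=Q$. Hence, up to diagonal unitary matrices on both sides, $\widehat M_\kappa=g\,\Omega_\sigma(y,\zeta)$. Here $\sigma_{ij}=\epsilon_{ij}(\epsilon'_{ij})^\delta$, and $y_a$ is the Fourier coefficient of $\chi(X_{t,a})|_{\Gamma'}$ at the character
\[
z\longmapsto\xi(z)\,\psi_E(-c\mu(z_1))\,\psi(-ct(z_2)).
\]
So $\lambda_\kappa$ is a fixed multiple of $\sum_a|y_a|^2$. As $\mu$ varies, the first component of this character runs through all characters of $\ker\ell_t$.

If $\delta=1$, then Parseval's identity on $\ker\ell_t$ and complementarity on $\Gamma_2$ and $\Gamma_3$ show that $\sum_\mu\lambda_{(t,\mu)}$ is independent of $\xi$. If $\delta=0$, then $\chi(X_{t,a})$ depends only on $z_3$. Thus $y_a=0$ unless the displayed character is trivial on $\ker\ell_t\times\Gamma_2$, and this determines first $t$ and then $\mu$. For that pair, $\sum|y_a|^2$ is constant by complementarity on $\Gamma_3$. The claim is proved.

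\smallskip\noindent{\it Step 3: a weighing matrix.}
Let $M_\kappa$ act on $I^u\times\Z_{4u}\times\Gamma$ through the $\kappa$-th copy of $I$, and as the identity on the other copies. Form $U=K(M_1,\ldots,M_u)$, where the signs are taken in $G_2$ and the adjoint of a matrix over $G$ is its transpose with inverted entries. After the Fourier transform, the $\widehat M_\kappa$ are normal by \eqref{eq:flat}, and they commute because they act on different tensor factors. If $\delta=1$, then $\chi(U)\chi(U)^*$ is scalar by Lemma~\ref{lem:koszul} and \eqref{eq:flat}. If $\delta=0$, the signs disappear, but only one $\widehat M_\kappa$ is nonzero, and the same conclusion holds. Therefore $U$ is a weighing matrix over $G$.

It is indexed by $\mathcal V\times\Gamma$, where $\mathcal V=\F_2^u\times I^u\times\Z_{4u}$. An entry is non-blank precisely when its two $\mathcal V$-coordinates are adjacent in a certain undirected graph, which does not depend on $\Gamma_3$. Colour a vertex with $\Z_{4u}$-coordinate $p\in\{0,\ldots,4u-1\}$ by the pair consisting of $\lfloor p/2\rfloor$ and the sum of its $u$ coordinates in $\Z_h$.

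Every vertex has exactly one neighbour of each of the $w=2uh$ colours. Indeed, the change in $p$ is an arbitrary odd residue $\pm(2\kappa-1)$, which determines $\kappa$ and the new $\Z_2$-coordinate in the $\kappa$-th copy of $I$; the new $\Z_h$-coordinate there is arbitrary. Thus we may write $\mathcal V=[w]\times[L]$, where $[w]$ is the set of colours, and the edges from colour $a$ to colour $a'$ define a permutation $\pi_{aa'}$ of $[L]$. Both $w$ and $L$ are products of powers of $2$ and $s$.

\smallskip\noindent{\it Step 4: removing the blanks.}
Make two choices of $\Gamma_3$ of order divisible by $L$. They give weighing matrices $U_b$ and groups $\Gamma^{(b)}$ for $b=1,2$. Write $\Gamma^{(b)}=[L]\times B_b$ as sets. On the set
\[
[w]\times\Gamma^{(1)}\times[w]\times\Gamma^{(2)},
\]
let $U_1$ act with the following coordinates: the first $[w]$ and the factor $[L]$ of $\Gamma^{(2)}$ serve as $\mathcal V$, and $\Gamma^{(1)}$ serves as $\Gamma$. It acts as the identity on the other coordinates. Let $U_2$ act with the roles of $1$ and $2$ exchanged. The paths contributing to $U_1U_2$ are
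\[
(a_1,l_1,g_1,a_2,l_2,g_2)\to(a_1',l,g_1',a_2,\pi_{a_1a_1'}l_2,g_2)\to(a_1',\pi_{a_2a_2'}l,g_1',a_2',l_2',g_2'),
\]
with $l$ and the primed letters arbitrary. Any two elements are joined by exactly one such path. So $U_1U_2$ has all its entries in $G$, and it is a GH matrix of order $w^2|\Gamma^{(1)}||\Gamma^{(2)}|$. Fixing the first choice of $\Gamma_3$ and varying the second by Lemma~\ref{lem:comp} gives all the required orders.
\end{proof}

\section{Absorbable subspaces}\label{sec:abs}
By Theorem~\ref{thm:gh}, we can fix $k_0\ge3$ such that $q^j$, $2q^j$ and $sq^j$ are admissible for all $j\ge k_0-2$. We then fix $e\ge k_0$ such that $q^jd$ and $q^j/d$ are admissible whenever $j\ge e$ and $d=2^as^b$ with $0\le a,b\le k_0$. Put
\[
D=q^{k_0},\qquad m=q^e.
\]
These choices make all the orders used below admissible.

Let $r\in\{2,s\}$. An {\it $r$-simplex} on $X$ is a space $A(g)$, extended by zero to $X$, where $g\colon C\to G_r$ is a balanced map on a subset $C\subseteq X$. We call $C$ its {\it support} and $|X|/|C|$ its {\it index}.

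A subspace $T\subseteq V_0(X)$ is {\it absorbable} if for every $i\ge0$ there is $j\ge i$ such that
\[
T\oplus\bigl(V(X\times G^j)\ominus V(X\times G^i)\bigr)
\]
is decomposable. Decomposable spaces are absorbable. So are orthogonal sums of absorbable spaces, since the summands can be treated one after another.

In the two lemmas below, $X=W\times X'$, where $|W|=m$ and $|X'|$ is a power of $q$ with $|X'|\ge m$. Their hypotheses persist when $X'$ is replaced by $X'\times G^i$, so it suffices to verify absorbability for $i=0$. We write $\pi$ and $\pi'$ for the projections of $G$ onto $G_r$ and onto the other factor.

\begin{lemma}\label{lem:abs1}
Let $g_1,\ldots,g_{m-1}\colon X'\to G_r$ be balanced maps with the $A(g_t)$ mutually orthogonal. Then $T=V(W)\otimes\bigoplus_tA(g_t)$ is absorbable.
\end{lemma}
\begin{proof}
Let $Y=G^e$, and let $K$ be a normalized GH matrix over $G$ with columns indexed by $Y$. Define $f_t(y,z)=z+K_t(y)$ on $Y\times G$. By \eqref{eq:gh},
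\[
V(X\times Y\times G)\ominus V(X)=\bigl(V(X)\otimes V_0(Y)\bigr)\oplus\bigoplus_{t=0}^{m-1}V(X)\otimes A(f_t).
\]
The summand with $t=0$ is decomposable. For $t\ge1$, write $X'=G_r\times X''$ so that $g_t$ is the first coordinate. Then $V(X)\otimes A(f_t)$ is the sum of $V(W)\otimes V(g_t)\otimes A(f_t)$ and a space which is decomposable by Lemma~\ref{lem:tower}(1). We combine the former with $V(W)\otimes A(g_t)$, using the identity
\[
A(g_t)\oplus\bigl(V(g_t)\otimes A(f_t)\bigr)=A(\pi f_t)\oplus\bigl(V(\pi f_t)\otimes A(f_t')\bigr),\qquad f'_t=(g_t,\pi'f_t).
\]
Both sides consist of the mean-zero functions of the pair $(g_t,f_t)$. The map $f_t'$ takes $q$ values, so $V(W)\otimes V(\pi f_t)\otimes A(f_t')$ is decomposable.

It remains to treat $V(X)\otimes V_0(Y)$ together with
\[
V(W)\otimes\bigoplus_{t\ge1}A(\pi f_t)=V(W)\otimes V_0(Y)\otimes A(\pi z).
\]
Their sum is
\[
\bigl(V(W)\otimes V(\pi z)\otimes V_0(Y)\bigr)\oplus\bigl(V(W)\otimes V_0(Y)\otimes V_0(X')\bigr),
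\]
and both terms are decomposable by Lemma~\ref{lem:tower}.
\end{proof}

\begin{lemma}\label{lem:abs2}
Let $S_1,S_2,\ldots$ be mutually orthogonal $r$-simplices of index $D$ on $X'$. Suppose that their supports form the multiset $(m-1)\mathcal C$, where $\mathcal C$ is regular. Then $T=V(W)\otimes\bigoplus_tS_t$ is absorbable.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:lattice}, there are partitions of $X'$ into $D$ equal classes with
\[
\mathcal C+\cP_1+\cdots+\cP_a=\cP'_1+\cdots+\cP'_b.
\]
For each $\cP_l$, adjoin $m-1$ further factors $G$ to $X$, one at a time. When a factor with coordinate $z$ is adjoined to the current set $\widetilde X$, the new part of the function space is $V(\widetilde X)\otimes A(z)$. Writing $\widetilde X=W\times\cP_l\times X''$ as sets and using Lemma~\ref{lem:tower}(1), we split this part into a decomposable space and
\[
V(W)\otimes V(\cP_l)\otimes A(\pi z),\qquad V(W)\otimes V(\cP_l)\otimes V(\pi z)\otimes A(\pi'z).
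\]
By \eqref{eq:gh}, the second space is a sum of $Dr$ spaces $V(W)\otimes A(g)$ with $g$ taking $q/r$ values. The total number of these is a multiple of $m-1$, so their sum is absorbable by Lemma~\ref{lem:abs1}.

The first space is the tensor product of $V(W)$ with a sum of $r$-simplices supported on the classes of $\cP_l$. All these simplices, together with the $S_t$, can be arranged in $b(m-1)$ groups, each supported on the classes of some $\cP'_l$. A group spans a space $V(\cP_l')\otimes A(g)$, where $g$ is balanced on each class. By \eqref{eq:gh}, this is a sum of $D$ spaces $A(g')$ with $g'$ taking $r$ values. The total number is again a multiple of $m-1$, and Lemma~\ref{lem:abs1} completes the proof.
\end{proof}

\section{Frames and tight $2$-designs}\label{sec:main}
Fix a set $X_0$ of size $D$, and let $o$ be the space of constant functions on it. A {\it frame} $\cD$ is an orthogonal decomposition of $V(X_0)$ into $o$, some columns, and some $2$-simplices and $s$-simplices, subject to two conditions:
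\begin{itemize}
\item each simplex $S$ has index $d(S)=2^as^b$ with $0\le a,b\le k_0$;
\item for each $r\in\{2,s\}$, the function $\sum_Sd(S)1_{\operatorname{supp}S}$, summed over the $r$-simplices of $\cD$, is constant.
\end{itemize}
Let $\mathcal A$ be the free abelian group on $o$ and all simplices on $X_0$. Let $[\cD]\in\mathcal A$ be the sum of the members of $\cD$ other than its columns.

\begin{proposition}\label{prop:frames}
There are finite families of frames $(\cD_v)_{v\in\mathcal I}$ and $(\cD_w)_{w\in\mathcal J}$ such that
\[
\sum_{v\in\mathcal I}[\cD_v]=o+\sum_{w\in\mathcal J}[\cD_w].
\]
\end{proposition}
\begin{proof}
Let $\mathcal K$ be the quotient of $\mathcal A$ by all differences $[\cD]-[\cD']$. It suffices to show that the common class of all frames in $\mathcal K$ equals $o$.

A partition of $X_0$ into $2^is^j$ equal classes is said to have {\it level} $(i,j)$. If $\cP'$ refines $\cP$ by cutting every class into $r\in\{2,s\}$ equal parts, then $V(\cP')\ominus V(\cP)$ is a sum of $r$-simplices supported on the classes of $\cP$. So a chain of such refinements from the trivial partition to the discrete one gives a frame. Let $\beta(\cP)\in\mathcal K$ be the sum of $o$ and the simplices in a chain from the trivial partition to $\cP$.

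Any decomposition of $V(\cP)$ satisfying the conditions on a frame has class $\beta(\cP)$, because any two such decompositions extend to frames by the same chain above $\cP$. In particular, $\beta(\cP)$ is well defined, and it equals $o$ on level $(1,1)$, where $V(\cP)\ominus o$ is a column.

\smallskip\noindent{\it Step 1: dependence on the level.}
Suppose that $\cP''$ cuts each class of $\cP$ into $r^2$ equal parts, labelled by $\F_r^2$. The $r+1$ parallel classes of lines give intermediate partitions $\cP'_0,\ldots,\cP'_r$, and $V(\cP'')\ominus V(\cP)=\bigoplus_l(V(\cP'_l)\ominus V(\cP))$. Hence
\begin{equation}\label{eq:plane}
\beta(\cP'')+r\beta(\cP)=\sum_{l=0}^r\beta(\cP_l').
\end{equation}
Assume that $\beta$ is constant on the level of the $\cP'_l$. Then $r\beta(\cP)$ is unchanged when we exchange subsets $B\subset C$ and $B'\subset C'$ of two classes with $|B|=|B'|=|C|/r^2$, since the old and the new partition have a common refinement $\cP''$. An exchange of two points $\xi\in C$ and $\xi'\in C'$ is a composition of two such moves: choose $\xi\in B$ and $\xi'\notin B'$, exchange $B$ with $B'$, and then exchange $B'$ with $(B\setminus\xi)\cup\xi'$. So $r\beta$ is constant on the level of $\cP$, and by \eqref{eq:plane}, $\beta$ is constant on the level of $\cP''$.

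By induction from level $(1,1)$, the function $\beta$ has a constant value $o+p_{ij}$ on each level $(i,j)$ with $1\le i,j\le k_0$. Our goal is $p_{k_0k_0}=0$. We have $p_{11}=0$; put $x=p_{21}$ and $y=p_{12}$. From \eqref{eq:plane},
\begin{equation}\label{eq:low}
2\beta=2o-x\ \text{ on level }(0,1),\qquad s\beta=so-y\ \text{ on level }(1,0).
\end{equation}
Apply \eqref{eq:plane} to the trivial partition with $r=2$ and multiply by $s$. This gives $s\beta=so-3y$ on level $(2,0)$. Applying \eqref{eq:plane} to that level with $r=s$ then gives $p_{22}=(s+1)x+3y$. For $i,j\ge1$, \eqref{eq:plane} is a second-order recurrence in each index, with characteristic roots $1$ and $r$. Writing $\langle j\rangle=(s^j-1)/(s-1)$, we conclude that
\begin{equation}\label{eq:pij}
p_{ij}=(2^{i-1}-1)\langle j\rangle\,x+(2^i-1)\langle j-1\rangle\,y.
\end{equation}

\smallskip\noindent{\it Step 2: three relations.}
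First, $q^j$ is admissible for $j\ge k_0-2$. By \eqref{eq:gh}, the step from level $(j,j)$ to level $(j+1,j+1)$ can then be filled with columns. Thus
\begin{equation}\label{eq:r1}
p_{j+1,j+1}=p_{jj}\qquad(j=k_0-2,\ k_0-1).
\end{equation}

Second, there is a GH matrix of order $2s$ over $G_s$. By \eqref{eq:gh}, the step from level $(1,1)$ to level $(1,2)$ is a sum of $2s$ spaces $V(\cP)\ominus o$ with $\cP$ of level $(0,1)$. By \eqref{eq:low},
\begin{equation}\label{eq:r2}
2y=-2sx.
\end{equation}

Third, we use a conference matrix. For any partition of level $(1,1)$, and any choice of one $2$-simplex supported on each class, the classes of these simplices add up to $x$. So the class $\gamma(C)\in\mathcal K$ of a $2$-simplex of index $q$ depends only on its support $C$. By Lemma~\ref{lem:lattice}, the sum of $\gamma$ over a multiset covering every point $\rho$ times is $\rho x$.

Take a partition of level $(1,2)$ with classes $C_l$, $l\in\Z_{qs}$, and a balanced $\pm1$-valued function $v_l$ on each $C_l$. The simplices $S_l$ spanned by the $v_l$ add up to $p_{22}-p_{12}$. Let $\Lambda\subset\Z_{qs}$ have size $s+1$. Multiplying $(v_l)_{l\in\Lambda}$ by a conference matrix gives another orthogonal basis of the same space. It consists of balanced $\pm1$-valued functions on the sets $\bigcup_{l'\in\Lambda\setminus l}C_{l'}$, which have index $q$. This replacement preserves the conditions on a frame, so
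\[
\sum_{l\in\Lambda}S_l=\sum_{l\in\Lambda}\gamma\Bigl(\bigcup_{l'\in\Lambda\setminus l}C_{l'}\Bigr)\quad\text{in }\mathcal K.
\]
Sum this over the cyclic intervals $\Lambda$ of length $s+1$ that start at an even residue. Each $l$ lies in $(s+1)/2$ of them, so $\frac{s+1}2(p_{22}-p_{12})=\frac{s+1}2\,sx$. That is,
\begin{equation}\label{eq:r3}
\tfrac{s+1}{2}\,(x+2y)=0.
\end{equation}

\smallskip\noindent{\it Step 3: conclusion.}
In $\mathcal K\otimes\Z[1/2]$, we have $y=-sx$ by \eqref{eq:r2}. Then \eqref{eq:pij} gives
\[
p_{jj}=(2^j-1-2^{j-1}\langle j\rangle)\,x,\qquad p_{j+1,j+1}-p_{jj}=-2^{j-1}\langle j\rangle(q-1)\,x.
\]
Since $\langle k_0-2\rangle$ and $\langle k_0-1\rangle$ are coprime, \eqref{eq:r1} implies $(q-1)x=0$. Hence $p_{k_0k_0}=p_{11}=0$ there.

Now invert all odd integers instead. As $s\equiv1\pmod4$, the number $(s+1)/2$ is odd, and \eqref{eq:r3} gives $x=-2y$. Then \eqref{eq:r2} reads $2(q-1)y=0$, so $2y=0$ and $x=0$. By \eqref{eq:pij}, $p_{jj}=(j-1)y$, and \eqref{eq:r1} gives $y=0$.

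Thus $p_{k_0k_0}$ is annihilated both by a power of $2$ and by an odd integer, and so it vanishes in $\mathcal K$.
\end{proof}

We now turn the formal identity into an orthogonal decomposition.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take the frames of Proposition~\ref{prop:frames}, with $\mathcal I$ and $\mathcal J$ disjoint. Put $\mathcal J_0=\mathcal J\cup\{0\}$ for a new index $0$, and let $\cD_0$ consist of $o$ alone. Match each term on the left of the identity with an equal term on the right. For $v\in\mathcal I$ and $w\in\mathcal J_0$, let $U_{vw}\subseteq V(X_0)$ be the sum of the members of $\cD_v$ that are matched to members of $\cD_w$. Its complement $U_{vw}^\perp$ in $V(X_0)$ is the sum of the other members of $\cD_v$. If $B_v$ and $B_w$ denote the sums of the columns of the frames, then
\begin{equation}\label{eq:match}
V(X_0)=B_v\oplus\bigoplus_wU_{vw}\quad(v\in\mathcal I),\qquad V(X_0)=B_w\oplus\bigoplus_vU_{vw}\quad(w\in\mathcal J),
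\end{equation}
while $\bigoplus_vU_{v0}=o$.

Introduce two {\it directions} $v,v'$ for each $v\in\mathcal I$, and one direction $w$ for each $w\in\mathcal J_0$. For each direction $i$, take a set $Z_i=W_i\times W_i'$ with $W_i=W_i'=G^e$, and put $X=X_0\times\prod_iZ_i$. For a set $\sigma$ of directions, let $L_\sigma=\bigotimes_{i\in\sigma}V_0(Z_i)$. Then
\[
V(X)=\bigoplus_\sigma V(X_0)\otimes L_\sigma,\qquad L_\sigma\otimes V(Z_i)=L_\sigma\oplus L_{\sigma\cup i}\quad(i\notin\sigma).
\]
For each $(v,w)\in\mathcal I\times\mathcal J_0$, consider the three spaces
\begin{equation}\label{eq:domino}
U_{vw}\otimes L_{\{v,v'\}}\otimes V(Z_w),\qquad U_{vw}^\perp\otimes L_{\{v,w\}}\otimes V(Z_{v'}),\qquad U_{vw}\otimes L_{\{w\}}\otimes V(Z_v).
\end{equation}
Together they fill $V(X_0)\otimes L_\sigma$ for $\sigma=\{v,v',w\}$ and $\sigma=\{v,w\}$, and they occupy $U_{vw}\otimes L_\sigma$ for $\sigma=\{v,v'\}$ and $\sigma=\{w\}$. By \eqref{eq:match}, all the spaces \eqref{eq:domino} are mutually orthogonal. Their complement in $V_0(X)$ is the sum of
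\begin{itemize}
\item the spaces $B_v\otimes L_{\{v,v'\}}$ for $v\in\mathcal I$ and $B_w\otimes L_{\{w\}}$ for $w\in\mathcal J$;
\item the space $V_0(X_0)\otimes V(Z_0)$, which comes from $\sigma=\emptyset$ and $\sigma=\{0\}$;
\item the spaces $V(X_0)\otimes L_\sigma$ for all other $\sigma$, which are nonempty.
\end{itemize}
Each of these is decomposable by Lemma~\ref{lem:tower}.

It remains to absorb the spaces \eqref{eq:domino}. Split them into pieces $S\otimes L_\sigma\otimes V(Z_i)$, where $S$ is a member of a frame and $\sigma\ne\emptyset$. If $S$ is $o$ or a column, the piece is decomposable by Lemma~\ref{lem:tower}. Fix a direction $i$ and $r\in\{2,s\}$, and consider the pieces with last factor $V(Z_i)$ in which $S$ is an $r$-simplex. They all have the same $\dim L_\sigma$, a positive power of $m^2-1$. Moreover, $S$ runs through the $r$-simplices of a single frame, each equally often:
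\begin{itemize}
\item for $i=w$, once through those of $\cD_w$ (there are none if $w=0$);
\item for $i=v$, once through those of $\cD_v$;
\item for $i=v'$, exactly $|\mathcal J_0|-1$ times through those of $\cD_v$.
\end{itemize}

Let $S$ have support $C$ and index $d$. Write $W_i'=Y_1\times Y_2$ as sets, with $|Y_1|=D/d$ and $|Y_2|=md/D$. We split $V(Y_1)$ according to the points of $Y_1$, and apply \eqref{eq:gh} over $G_r$ to $V(Y_2)$ and to the factors of $L_\sigma$. This expresses $S\otimes L_\sigma\otimes V(W_i')$ as a sum of $r$-simplices of index $D$. Their supports are the preimages of the sets $C\times\{y\}$, $y\in Y_1$, each occurring $(md/D)\dim L_\sigma$ times.

These multiplicities are divisible by $m-1$. They are proportional to $d$, so the second condition on a frame shows that the supports arising from all our pieces form a regular multiset. By Lemma~\ref{lem:abs2} with $W=W_i$, the sum of these pieces is absorbable.

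Hence $V_0(X)$ is absorbable, and so $V_0(X\times G^j)$ is decomposable for some $j$. Since $V_0(Y\times G)=V_0(Y)\oplus(V(Y)\otimes V_0(G))$, Lemma~\ref{lem:tower}(1) gives the same for every larger $j$. As $|X|$ is a power of $q$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:all}]
The case $e\ge2$ is excluded by \cite{H,N,GSV}. If $s$ is an odd prime power, then $2s$ is a sum of two squares if and only if $s\equiv1\pmod4$. So the case $e=1$ follows from Theorems~\ref{thm:shr} and~\ref{thm:main}.
\end{proof}

The dimensions $k$ produced by this proof are extremely large, and the smallest $k$ for $q=10$ remains unknown. We also do not know whether Theorem~\ref{thm:shr} is the only restriction on the alphabet size of a tight $2$-design. The first value not decided here is $q=12$.

\begin{thebibliography}{99}\small
\bibitem{BJL} T. Beth, D. Jungnickel and H. Lenz, {\it Design Theory}, 2nd ed., Cambridge Univ. Press, 1999.
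\bibitem{B} R. C. Bose, A note on the resolvability of balanced incomplete block designs, {\it Sankhy\=a} 6 (1942), 105--110.
\bibitem{BB} R. C. Bose and K. A. Bush, Orthogonal arrays of strength two and three, {\it Ann. Math. Statist.} 23 (1952), 508--524.
\bibitem{BCLS} B. W. Brock, R. Compton, W. de Launey and J. Seberry, On generalized Hadamard matrices and difference matrices: $Z_6$, arXiv:1510.06816.
\bibitem{Ch} Y. Q. Chen, On the existence of abelian Hadamard difference sets and a new family of difference sets, {\it Finite Fields Appl.} 3 (1997), 234--256.
\bibitem{C} R. Craigen, Signed groups, sequences, and the asymptotic existence of Hadamard matrices, {\it J. Combin. Theory Ser. A} 71 (1995), 241--254.
\bibitem{Daw} J. E. Dawson, A construction for generalized Hadamard matrices $GH(4q,EA(q))$, {\it J. Statist. Plann. Inference} 11 (1985), 103--110.
\bibitem{dL} W. de Launey, Generalized Hadamard matrices, in {\it Handbook of Combinatorial Designs}, 2nd ed., Chapman \& Hall/CRC, 2007.
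\bibitem{dLD} W. de Launey and J. E. Dawson, An asymptotic result on the existence of generalised Hadamard matrices, {\it J. Combin. Theory Ser. A} 65 (1994), 158--163.
\bibitem{D} P. Delsarte, An algebraic approach to the association schemes of coding theory, {\it Philips Res. Rep. Suppl.} 10 (1973).
\bibitem{GS} A. L. Gavrilyuk and S. Suda, Extremal orthogonal arrays, arXiv:2512.23459.
\bibitem{GSV} A. Gavrilyuk, S. Suda and J. Vidali, On tight $4$-designs in Hamming association schemes, arXiv:1809.07553.
\bibitem{GKLO} S. Glock, D. K\"uhn, A. Lo and D. Osthus, The existence of designs via iterative absorption, {\it Mem. Amer. Math. Soc.} 284 (2023).
\bibitem{G} M. J. E. Golay, Complementary series, {\it IRE Trans. Inform. Theory} 7 (1961), 82--87.
\bibitem{GJ} J. E. Graver and W. B. Jurkat, The module structure of integral designs, {\it J. Combin. Theory Ser. A} 15 (1973), 75--90.
\bibitem{GLT} V. Gruslys, I. Leader and T. S. Tan, Tiling with arbitrary tiles, {\it Proc. London Math. Soc.} 112 (2016), 1019--1039.
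\bibitem{H} Y. Hong, On the nonexistence of nontrivial perfect $e$-codes and tight $2e$-designs in Hamming schemes $H(n,q)$ with $e\ge3$ and $q\ge3$, {\it Graphs Combin.} 2 (1986), 145--164.
\bibitem{J} D. Jungnickel, On difference matrices, resolvable transversal designs and generalized Hadamard matrices, {\it Math. Z.} 167 (1979), 49--60.
\bibitem{LTS} C. W. H. Lam, L. Thiel and S. Swiercz, The non-existence of finite projective planes of order 10, {\it Canad. J. Math.} 41 (1989), 1117--1123.
\bibitem{LN} R. Lidl and H. Niederreiter, {\it Finite Fields}, 2nd ed., Cambridge Univ. Press, 1997.
\bibitem{N} R. Noda, On orthogonal arrays of strength 4 achieving Rao's bound, {\it J. London Math. Soc.} 19 (1979), 385--390.
\bibitem{P} R. E. A. C. Paley, On orthogonal matrices, {\it J. Math. Phys.} 12 (1933), 311--320.
\bibitem{PB} R. L. Plackett and J. P. Burman, The design of optimum multifactorial experiments, {\it Biometrika} 33 (1946), 305--325.
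\bibitem{R} C. R. Rao, Factorial experiments derivable from combinatorial arrangements of arrays, {\it J. Roy. Statist. Soc. Suppl.} 9 (1947), 128--139.
\bibitem{S51} S. S. Shrikhande, On the non-existence of affine resolvable balanced incomplete block designs, {\it Sankhy\=a} 11 (1951), 185--186.
\bibitem{S76} S. S. Shrikhande, Affine resolvable balanced incomplete block designs: a survey, {\it Aequationes Math.} 14 (1976), 251--269.
\end{thebibliography}
\end{document}
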